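\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{reduction}[theorem]{Reduction}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\mc}{maxcut}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\poly}{poly}

\title{Optimal MAX-CUT Gain Hardness\\ Against Nearly Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a graph has a cut containing a $\frac12+\eps$ fraction of its edges, semidefinite programming finds one containing a $\frac12+(1-o(1))\frac{\eps}{2\ln(1/\eps)}$ fraction.
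We prove that improving the leading constant in this guarantee is NP-hard under a reduction of \emph{quasi-linear} size.
Any such improvement therefore takes time $2^{N^{1-o(1)}}$ on $N$-vertex graphs, unless 3SAT can be solved in time $2^{n^{1-\Omega(1)}}$.
Earlier proofs of the logarithmic loss start from Unique Games or 2-to-2 games, which have subexponential algorithms, and cannot give this conclusion.
As a consequence, we determine the accuracy achievable for MAX-CUT on graphs with few normalized eigenvalues below $-\lambda$, for small $\lambda$.
Subspace enumeration attains additive error arbitrarily close to $\lambda/2$, and a smaller constant requires nearly exponential time even when there are no such eigenvalues.
The reduction runs a stopped random walk through the layers of a Label Cover instance.
\end{abstract}

\section{Introduction}

Semidefinite programming (SDP) gives the best polynomial-time approximation algorithms for MAX-CUT, unless $\mathrm{P}=\mathrm{NP}$.
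This was long known under the Unique Games Conjecture \cite{KKMO07,OW08}, and the conjecture has recently been proved \cite{Ope26a}.

Much less is known about algorithms with more time.
Constraint satisfaction problems are easy to approximate on graphs of low \emph{threshold rank}, meaning graphs with few large eigenvalues \cite{BRS11,GS11,AHRS25}.
By cutting an arbitrary graph into such pieces, Arora, Barak and Steurer \cite{ABS15} solved Unique Games in time $2^{N^{c}}$, where $c\to0$ as the completeness tends to $1$.
A reduction from Unique Games thus leaves room for a similar algorithm for its target, and \cite{ABS15} asked whether such algorithms exist for problems like MAX-CUT.
This paper concerns that question:
\begin{quote}
\centering
\emph{Can subexponential time find better cuts than semidefinite programming?}
\end{quote}

Write $\mc(G)$ for the largest fraction of edges in a cut of $G$, and $\lambda_{\min}(G)$ for the least eigenvalue of the normalized adjacency matrix.
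A random cut has expected value $\frac12$, and the amount by which a cut exceeds $\frac12$ is its \emph{gain}.
If the optimal gain is $\eps$, then SDP rounding achieves gain $\Omega(\eps/\log(1/\eps))$ \cite{FL06,CW04}, and more precisely $(1-o(1))\,\eps/(2\ln(1/\eps))$ as $\eps\to0$ \cite{OW08}.

\paragraph{Our Contributions.}
We answer the question negatively for small $\eps$, down to the leading constant.
Beating the gain $\eps/(2\ln(1/\eps))$ by any fixed factor is as hard as solving 3SAT on instances of almost the same size.
To our knowledge, it was previously open even whether gain $\omega(\eps/\log(1/\eps))$ could be achieved in time $2^{N^{0.01}}$.

The hard graphs have $\lambda_{\min}\ge-(2+o(1))\eps$, so in the YES case they contain a cut that nearly attains the eigenvalue bound.
This identifies the limit of the algorithm of Anderson, Hopkins, Rajaraman and Steurer \cite{AHRS25}: the error it incurs by ignoring the eigenvalues above its threshold is asymptotically optimal, including the constant.

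\paragraph{Our Techniques, in Brief.}
Rounding loses a logarithm because a Gaussian must be scaled down to fit in $[-1,1]$.
A random walk that stops on reaching $\pm1$ fits without scaling.
We distribute the steps of such a walk among the layers of a Label Cover instance.
With consistent labels, each layer can tell when the walk has stopped.
With inconsistent labels it cannot, and the sum of the steps has Gaussian tails.
The proof is elementary apart from one black-box use of a quasi-linear PCP.

\subsection{Results}

\paragraph{MAX-CUT Near One Half.}
The main result is the following reduction.

\begin{theorem}[Optimal gain hardness at quasi-linear size]\label{thm:main}
For every $\eta>0$ there is $\eps_0>0$ such that the following holds for every $\eps\in(0,\eps_0)$.
There is a deterministic polynomial-time reduction from 3SAT formulas $\varphi$ of size $n$ to simple unweighted graphs $G$, with $n(\log n)^{O_{\eps}(1)}$ vertices and maximum degree $O_{\eps}(1)$, such that:
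\begin{enumerate}
\item if $\varphi$ is satisfiable, then $\mc(G)\ge\frac12+\eps$;
\item if $\varphi$ is unsatisfiable, then $\mc(G)\le\frac12+(1+\eta)\dfrac{\eps}{2\ln(1/\eps)}$;
\item in both cases, $\lambda_{\min}(G)>-2(1+\eta)\eps$.
\end{enumerate}
\end{theorem}

For running-time lower bounds we need only a weakening of the Exponential Time Hypothesis \cite{IPZ01} (compare \cite{MIT26}):
\begin{equation}\tag{H}\label{eq:H}
\text{for no $c>0$ can 3SAT formulas of size $n$ be decided in time } 2^{O(n^{1-c})}.
\end{equation}
The randomized form of \eqref{eq:H} gives the same conclusions for randomized algorithms.

\begin{corollary}\label{cor:time}
Fix $\eta>0$ and a sufficiently small $\eps>0$, and consider $N$-vertex graphs of optimal gain at least $\eps$.
Expected gain $(1-\eta)\eps/(2\ln(1/\eps))$ is achievable in polynomial time.
Under \eqref{eq:H}, gain $(1+\eta)\eps/(2\ln(1/\eps))$ is not achievable in time $2^{O(N^{1-c})}$ for any $c>0$.
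\end{corollary}

The algorithmic half is known \cite{OW08}.
Table~\ref{tab:prior} compares the hardness half with prior work.
The reductions in the middle two rows start from games whose soundness tends to $0$ with $\eps$.
Under \eqref{eq:H}, the subexponential algorithms for those games \cite{ABS15,Ste10} force the exponent $k(\eps)$ to tend to infinity.

\begin{table}[ht]
\centering
\caption{\label{tab:prior}Reductions from 3SAT to MAX-CUT with gain $\eps$ in the YES case}
\medskip
\begin{tabular}{|c|c|c|c|}
\hline
Paper & Gain in the NO case & Size & Time needed under \eqref{eq:H}\\
\hline
\cite{Has01} + \cite{MR10} & $(1-\Omega(1))\,\eps$ & $n^{1+o(1)}$ & $\exp(N^{1-o(1)})$\\
\cite{BK19} & $O(\eps/\log(1/\eps))$ & $n^{k(\eps)}$ & $\exp(N^{1/k(\eps)-o(1)})$\\
\cite{OW08} + \cite{Ope26a} & $(1+o(1))\,\eps/(2\ln(1/\eps))$ & $n^{k(\eps)}$ & $\exp(N^{1/k(\eps)-o(1)})$\\
\hline
This work & $(1+o(1))\,\eps/(2\ln(1/\eps))$ & $n(\log n)^{O_\eps(1)}$ & $\exp(N^{1-o(1)})$\\
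\hline
\end{tabular}
\end{table}

\paragraph{MAX-CUT on Low Threshold Rank Graphs.}
Say that an algorithm has \emph{additive error} $e$ if it finds a cut of expected value at least $\mc(G)-e$.

\begin{corollary}\label{cor:rank}
Fix $\eta\in(0,1)$ and a sufficiently small $\lambda>0$.
Let $k$ be the number of normalized eigenvalues of the input graph below $-\lambda$.
\begin{enumerate}
\item[(a)] Additive error $(1+\eta)\lambda/2$ is achievable in time $(1/(\eta\lambda))^{O(k)}\poly(N)$.
\item[(b)] Under \eqref{eq:H}, additive error $(1-\eta)\lambda/2$ is not achievable in time $2^{O(N^{1-c})}$ for any $c>0$, even when $k=0$.
\end{enumerate}
\end{corollary}

Part (a) is the algorithm of \cite{AHRS25} with its constants tracked.
In part (b), a lower bound of some small multiple of $\lambda$ already follows by diluting APX-hard instances; what is new is the matching constant.
When $k=0$ a random cut has additive error at most $\lambda/2$, so in the worst case it is asymptotically optimal.

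\paragraph{What Remains Open?}
Theorem~\ref{thm:main} is sharp as $\eps\to0$.
It does not determine the best cut value at a fixed $\eps$ exactly.
In particular, we do not settle whether subexponential time can beat the Goemans--Williamson ratio $0.878\ldots$ \cite{GW95}, whose worst case has $\mc(G)\approx0.845$.

\subsection{Techniques}

\paragraph{Bounded Vectors in a Subspace.}
When the gain is small, a cut problem can simulate a quadratic form on the solid cube with coefficients of either sign.
Following \cite{ABHKS05,KO09}, we aim for a form like
\[
\gamma\|f\|^2-\operatorname{dist}(f,U)^2,\qquad |f|\le1,
\]
where $U$ is a subspace of functions on a probability space and $\gamma$ is tiny.
If $U$ contains a $\pm1$-valued function, the optimum is $\gamma$.
If instead $f$ has to track a Gaussian of variance $\sigma^2$, it pays roughly $e^{-1/(2\sigma^2)}$ for the tail outside $[-1,1]$.
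This forces $\sigma^2\le(1+o(1))/(2\ln(1/\gamma))$, which is the desired gap.

The gain of the resulting graph is proportional to $\gamma$ divided by the total edge weight.
To preserve the leading constant, that weight must be $\gamma^{-o(1)}$.
The difficulty is to enforce consistency between labels so cheaply.
With Unique Games, long codes can be compared directly through the constraint permutations.
For a general Label Cover instance, comparing the linear parts of long codes costs a factor that grows with the alphabet.

\paragraph{A Walk That Stops Only If the Labels Agree.}
Our reduction has no test that compares two labels.
It samples a chain of $t=m^3$ nested views of the instance, so that a label of a later view determines labels of all earlier ones.
View $j$ gets a random table $\xi_j$, with one sign per label.
A label $a$ of view $j$ then sees a walk of length $j$, with one step from each table so far.
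Let $\alpha_j(a)\in\{0,1\}$ indicate that this walk has not reached $\pm m$ before step $j$.
If the views choose labels $a_1,\dots,a_t$, the function that $f$ must track is
\[
g=\frac1m\sum_{j=1}^t\alpha_j(a_j)\,\xi_j(a_j).
\]
Its variance is close to $1$ for every choice of labels.
If the labels are consistent, then $mg$ is a single stopped walk and $|g|\le1$.
If they are pairwise inconsistent, each layer bases its decision to stop on signs that are not steps of $g$.
Conditioned on those signs, $g$ is a sum of small independent terms.
It suffices to take $m$ polylogarithmic in $1/\gamma$, and the total edge weight is $m^3$ regardless of the alphabet.

A general cut chooses a linear combination of labels in each view.
Section~\ref{sec:tails} handles this by conditioning on the signs that have a large effect on the stopping decisions.

\paragraph{From Polynomial to Quasi-Linear Size.}
The usual multilayered Label Cover \cite{DGKR05} takes a product with at least one factor per layer.
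We instead let view $j$ be the ball of radius $j$ around the $j$th vertex of a random walk in the constraint graph.
These balls are nested, and on a bounded-degree graph the number of such chains is linear.

\subsection{Related Work}

\paragraph{Hardness of MAX-CUT gain.}
Khot and O'Donnell \cite{KO09} showed that the logarithmic loss is necessary under the Unique Games Conjecture, and O'Donnell and Wu \cite{OW08} determined the entire approximation curve.
Bhangale and Khot \cite{BK19} obtained NP-hardness up to a constant factor from the 2-to-2 theorem.
The recent direct proof that the Goemans--Williamson ratio is optimal \cite{Ope26b} starts from 2-to-1 games of small soundness, so it is subject to the same limitation on size.

\paragraph{Quadratic programming.}
Reductions from Label Cover to quadratic optimization over the hypercube \cite{ABHKS05,MZ24} measure the hardness factor in terms of the number of variables.
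Here the relevant parameter is the optimum relative to the total weight.

\paragraph{Subexponential algorithms.}
Threshold rank decompositions also apply to $d$-to-1 games \cite{Ste10}, and they show that subexponential-size linear programs beat a random cut \cite{HST20}.
Ebrahimnejad and Oveis Gharan \cite{EO26} recently ruled out a geometric route to subexponential algorithms for Sparsest Cut.

\paragraph{Short PCPs and stopped walks.}
Label Cover with small soundness is NP-hard at almost-linear size \cite{MR10} and at quasi-linear size \cite{BMV24}.
Assignments to balls along a random walk are the basis of Dinur's gap amplification \cite{Din07}.
Generating a sign by a stopped walk is the simplest case of Skorokhod embedding, and has been used for SDP rounding \cite{ABGNSS20}.
We are not aware of a prior use in the soundness of a reduction.

\section{Preliminaries}

\paragraph{Weighted Graphs and Gain.}
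It is convenient to allow loops and fractional cuts.

\begin{definition}[Gain]
A \emph{weighted graph} $\Gamma$ is a distribution on unordered pairs $uv$ from a finite set, with $u=v$ allowed.
Let $\pi$ be the law of a random endpoint.
For a real function $f$ on the vertices, put $\gain(f)=-\frac12\E_{uv}f(u)f(v)$, and define
\[
\gain(\Gamma)=\max_{|f|\le1}\gain(f),\qquad
\lambda_{\min}(\Gamma)=\min_{\E_\pi f^2=1}\ \E_{uv}f(u)f(v).
\]
\end{definition}

Without loops, $\gain(f)$ is multilinear in $f$, and so $\gain(\Gamma)=\mc(\Gamma)-\frac12$.
We recall the rounding algorithm for completeness.

\begin{fact}[\cite{CW04,OW08}]\label{fact:alg}
If $\mc(G)\ge\frac12+\eps$, a cut of expected gain $(1-o(1))\eps/(2\ln(1/\eps))$ can be found in polynomial time.
\end{fact}

\begin{proof}
The SDP gives jointly Gaussian variables $g_u\sim\mathcal N(0,1)$ with $\E_{uv}\E g_ug_v\le-(2-o(1))\eps$.
Let $T^2=2\ln(1/\eps)+4\ln\ln(1/\eps)$, and let $\phi(g)$ be $g/T$ truncated to $[-1,1]$.
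Round the vertices independently with means $\phi(g_u)$.
The linear Hermite coefficient of $\phi$ is $(1-o(1))/T$.
The remaining part has squared norm at most $\E(\phi(g)-g/T)^2=O(e^{-T^2/2})=o(\eps/T^2)$.
So the expected gain is at least $(1-o(1))\eps/T^2$.
\end{proof}

A standard blow-up removes weights and loops.

\begin{lemma}\label{lem:unweight}
Fix $K$ and $\rho>0$.
Suppose that every vertex of $\Gamma$ lies in between $1$ and $K$ edges, and that the nonzero edge probabilities are rational and within a factor $K$ of each other.
In polynomial time one can construct a simple graph $G$, larger by a factor $O_{K,\rho}(1)$ and of degree $O_{K,\rho}(1)$, with
\[
|\mc(G)-\tfrac12-\gain(\Gamma)|\le\rho,\qquad \lambda_{\min}(G)\ge\min\{\lambda_{\min}(\Gamma),0\}-\rho.
\]
\end{lemma}

\begin{proof}
Let $P$ be the symmetric matrix of the form $\E_{uv}f(u)f(v)$, scaled to have largest entry $1$.
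Its nonzero entries are at least $1/(2K)$.
Replace each vertex by $R$ copies.
Replace each nonzero $P_{uv}$ by an $R\times R$ zero-one block that differs from the constant block $P_{uv}$ by at most $R^{2/3}$, in operator norm and in every row and column sum.
Keep the whole matrix symmetric with zero diagonal.
Random blocks work for large $R$, so suitable blocks can be found by exhaustive search.

Let $A$ and $D$ be the resulting adjacency and degree matrices.
As $R\to\infty$, each copy of $u$ has degree $(1\pm o(1))R(P\mathbf1)_u$.
For a vector $y$, let $f(u)$ be its average over the copies of $u$. Then
\[
y^\top Ay=R^2f^\top Pf\pm o(1)\,y^\top Dy,\qquad R^2\sum_u(P\mathbf1)_uf(u)^2\le(1+o(1))\,y^\top Dy.
\]
This gives the eigenvalue bound.
It also gives the cut estimate, because every $f$ with $|f|\le1$ is entrywise within $2/R$ of the averages of a $\pm1$ vector.
\end{proof}

\paragraph{Label Cover.}
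A \emph{game} is a bipartite multigraph with a constraint on the pair of labels at the ends of each edge.
Its \emph{value} is the largest fraction of constraints satisfied by a labeling.
We will not use the projection property of Label Cover.

\begin{theorem}[Bafna--Minzer--Vyas \cite{BMV24}]\label{thm:pcp}
For every $\delta>0$ there is a polynomial-time reduction from 3SAT formulas of size $n$ to games of size $n(\log n)^{O_\delta(1)}$ with $O_\delta(1)$ labels.
Satisfiable formulas give value $1$, and unsatisfiable formulas give value at most $\delta$.
\end{theorem}

\begin{lemma}\label{lem:regular}
In Theorem~\ref{thm:pcp}, the multigraph may be taken $d$-regular with $d=O_\delta(1)$.
\end{lemma}

\begin{proof}
This is the usual expander replacement.
Start with soundness $\delta/2$ and $q$ labels.
Replace each vertex $u$ by a cloud of vertices $(u,e)$, one for each edge $e$ at $u$.
On each cloud fix an auxiliary $d_0$-regular multigraph whose nontrivial normalized eigenvalues have absolute value at most $\delta/(4\sqrt q)$.
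For each edge $e=uv$, put the constraint of $e$ between every auxiliary neighbor of $(u,e)$ and every auxiliary neighbor of $(v,e)$.
The new game is $d_0^2$-regular, and it is satisfiable if the old one is.

Given a labeling, let $\mu_{u,e}$ be the law of the label of a random auxiliary neighbor of $(u,e)$, and let $\mu_u$ be its average over the cloud.
Expansion and Cauchy--Schwarz give $\E_e\|\mu_{u,e}-\mu_u\|_1\le\delta/4$.
Labeling each old vertex $u$ independently from $\mu_u$ therefore loses at most $\delta/2$ in value.
\end{proof}

\section{Reduction and Analysis}

Throughout, $\eps$ is sufficiently small and
\[
L=\ln(1/\eps),\qquad m=\lceil L^2\rceil,\qquad t=m^3,\qquad \tau=e^{-m^3},\qquad \delta=\tau^3.
\]
We also fix a rational number $\gamma$ with
\begin{equation}\label{eq:gamma}
(1+3/m)\,\eps\ \le\ \frac{\gamma}{2m^3}\ \le\ (1+4/m)\,\eps .
\end{equation}
Note that $\gamma=\eps^{1-o(1)}$.

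\begin{theorem}\label{thm:weighted}
Let $\kappa\in(0,1]$, and let $\eps$ be sufficiently small in terms of $\kappa$.
Given a $d$-regular game with vertex set $X$ and $q$ labels, where $d$ and $q$ are fixed, one can construct in polynomial time a weighted graph $\Gamma$ on $O_{\eps,d,q}(|X|)$ vertices.
It satisfies the hypotheses of Lemma~\ref{lem:unweight} with $K=O_{\eps,d,q}(1)$, and:
\begin{enumerate}
\item if the game has value $1$, then $\gain(\Gamma)\ge(1+1/m)\eps$;
\item if the game has value at most $\delta$, then $\gain(\Gamma)\le(1+3\kappa)\eps/(2L)$;
\item in all cases, $\lambda_{\min}(\Gamma)\ge-2(1+\kappa)\eps$.
\end{enumerate}
\end{theorem}

The results of the introduction follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:time}]
Compose Theorem~\ref{thm:pcp}, Lemma~\ref{lem:regular}, Theorem~\ref{thm:weighted} with $\kappa=\min\{1,\eta/4\}$, and Lemma~\ref{lem:unweight} with $\rho=\eps/m=o(\eps/L)$.
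This proves the theorem.
For the corollary, use Fact~\ref{fact:alg} and apply the theorem with $\eta/2$.
An algorithm running in time $2^{O(N^{1-c})}$ would decide 3SAT in time $2^{O(n^{1-c/2})}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
For (b), apply Theorem~\ref{thm:main} with $\eta/3$ in place of $\eta$ and $\eps=\lambda/(2+2\eta/3)$.
The graphs have $k=0$, and the two cases differ in value by at least $(1-1/L)\eps>(1-\eta)\lambda/2$.

For (a) we follow \cite{AHRS25}.
Let $M=-D^{-1/2}AD^{-1/2}$, and let $\Pi$ project onto its eigenvectors with eigenvalue above $\lambda$.
A cut $y$ has gain $y^\top D^{1/2}MD^{1/2}y/(2\Tr D)$.
Enumerate $v$ over a $\sqrt{\eta\lambda\Tr D/2}$-net of the ball of radius $\sqrt{\Tr D}$ in the range of $\Pi$.
For each $v$, solve the degree-two relaxation subject to $\widetilde{\mathbb E}\|\Pi D^{1/2}y-v\|^2\le\eta\lambda\Tr D/2$.
An optimal cut is feasible for some $v$.
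If $C\succeq0$ is the pseudocovariance of $D^{1/2}y$, independent rounding loses
\[
\frac{\langle M,C\rangle}{2\Tr D}\le\frac{\lambda\Tr C+\Tr(\Pi C\Pi)}{2\Tr D}\le(1+\eta/2)\frac\lambda2 .
\]
The remaining slack covers the numerical error of the SDP solver.
\end{proof}

\subsection{The graph}

For $x\in X$ and $j\in[t]$, let $\Sigma_j(x)$ be the set of labelings of the radius-$j$ ball around $x$ that satisfy every constraint inside the ball.
If one of these sets is empty, the game is unsatisfiable, and we output a sufficiently large clique of constant size.
Assume from now on that none is empty.

Let $\omega=(x_1,\dots,x_t)$ be a simple random walk in the game graph from a uniform starting vertex.
Each $x_j$ is uniform by regularity.
Given $\omega$, write $\Sigma_j=\Sigma_j(x_j)$.
The balls are nested, so each $a\in\Sigma_j$ has a restriction $a|_i\in\Sigma_i$ for every $i\le j$.

Let $\xi=(\xi_1,\dots,\xi_t)$ consist of independent uniform tables $\xi_j\in\{\pm1\}^{\Sigma_j}$.
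Starting from $S_0=0$, define for $a\in\Sigma_j$
\[
\alpha_j(a)=\mathbf1\big[\,|S_{j-1}(a|_{j-1})|<m\,\big],\qquad
S_j(a)=S_{j-1}(a|_{j-1})+\alpha_j(a)\xi_j(a).
\]
The indicator $\alpha_j(a)$ depends only on the signs $\xi_i(a|_i)$ with $i<j$, and it is unchanged when $\xi$ is negated.
For a fixed label $a$, the sequence $S_i(a|_i)$ is a simple random walk stopped at $\pm m$.
Hence $p_j=\E_\xi\alpha_j(a)$ depends only on $j$ and $m$.
The expected stopping time is $m^2$, so the walk stops by time $t$ with probability at least $1-1/m$.
Its second moment at time $t$ is $\sum_jp_j$, which gives
\begin{equation}\label{eq:pj}
1-\frac1m\ \le\ \frac1{m^2}\sum_{j=1}^tp_j\ \le\ 1 .
\end{equation}

\begin{reduction}\label{red:main}
The vertices of $\Gamma$ lie in layers $0,1,\dots,t$, each with a probability measure.
\begin{itemize}
\item Layer $0$ consists of the pairs $(\omega,\xi)$, distributed as above.
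\item Layer $j\ge1$ consists of the triples $(j,x,\zeta)$, with $x$ uniform in $X$ and $\zeta$ uniform in $\{\pm1\}^{\Sigma_j(x)}$.
\end{itemize}
For a vertex $u$, let $-u$ be the vertex obtained by negating its tables.
There are three kinds of edges, and each stated weight is spread according to the distribution described.
\begin{enumerate}
\item For each $j\ge1$, put weight $4/m$ on the following \emph{cross edges}.
Sample $(\omega,\xi)$, then sample $\zeta\in\{\pm1\}^{\Sigma_j}$ with independent entries of mean $\frac12\alpha_j(a)\xi_j(a)$.
Join $(\omega,\xi)$ to $(j,x_j,-\zeta)$.
\item For each $j\ge1$ and random $u$ in layer $j$, put weight $1/m$ on the edge from $u$ to $-u$, and weight $1/m+p_j/m^2$ on the loop at $u$.
\item For random $u$ in layer $0$, put weight $B$ on the edge from $u$ to $-u$, and weight $B+1-\gamma$ on the loop at $u$.
\end{enumerate}
Choose $B$ so that the total weight is $m^3$, and divide all weights by $m^3$.
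\end{reduction}

By \eqref{eq:pj}, $2B\ge m^3-6m^2-2\ge(1-7/m)m^3$; in particular $B\ge m^2$.
Given $\omega$ and $\xi_1,\dots,\xi_{j-1}$, the table $\zeta$ in a cross edge is uniform.
Thus both endpoints of every kind of edge are distributed according to their layers.

The sets $\Sigma_j(x)$ have bounded size, and each $x$ lies on boundedly many walks.
So $\Gamma$ has $O(|X|)$ vertices and bounded degree, and all nonzero edge probabilities are $\Theta(1/|X|)$, with constants depending on $\eps,d,q$.
It remains to prove the three items of Theorem~\ref{thm:weighted}.

\subsection{Completeness and the least eigenvalue}

For a function $f$ on the vertices, write $f_j$ for its restriction to layer $j$.
Norms and inner products of functions refer to the layer measures.
Call $f$ \emph{odd} if $f(-u)=-f(u)$ and \emph{even} if $f(-u)=f(u)$.
With $\zeta$ sampled as in a cross edge, define
\[
(K_jf_j)(\omega,\xi)=2\E_\zeta f(j,x_j,\zeta),\qquad
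Q(f)=\|f_0\|^2-\frac2m\sum_{j=1}^t\langle f_0,K_jf_j\rangle+\sum_{j=1}^t\frac{p_j}{m^2}\|f_j\|^2 .
\]

\begin{lemma}\label{lem:odd}
Replacing $f$ by its odd part does not decrease $\gain(f)$.
If $f$ is odd, then $2m^3\gain(f)=\gamma\|f_0\|^2-Q(f)$.
\end{lemma}

\begin{proof}
The identity is read off from Reduction~\ref{red:main}.
The edge distribution is invariant under negating both endpoints, so the gain of $f$ is the sum of the gains of its odd and even parts.
For even $f$, the cross edges contribute at most
\[
\sum_{j=1}^t\frac2m\big(\|f_0\|^2+\|f_j\|^2\big)=2m^2\|f_0\|^2+\frac2m\sum_{j=1}^t\|f_j\|^2
\]
to $2m^3\gain(f)$.
The other edges contribute at most $-2B\|f_0\|^2-\frac2m\sum_{j\ge1}\|f_j\|^2$.
Since $B\ge m^2$, the total is nonpositive.
\end{proof}

Let $\widehat f_{j,x}(J)$, for $J\subseteq\Sigma_j(x)$, be the Fourier coefficients of $\zeta\mapsto f(j,x,\zeta)$.
Put $w_{j,x}(a)=\widehat f_{j,x}(\{a\})$ and
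\begin{equation}\label{eq:g}
g(\omega,\xi)=\frac1m\sum_{j=1}^t\sum_{a\in\Sigma_j}w_{j,x_j}(a)\,\alpha_j(a)\,\xi_j(a).
\end{equation}

\begin{lemma}\label{lem:penalty}
If $f$ is odd, then $Q(f)\ge\frac12\|f_0-g\|^2$.
If moreover every $f(j,x,\cdot)$ is linear, then $Q(f)=\|f_0-g\|^2$.
\end{lemma}

\begin{proof}
Since the entries of $\zeta$ are independent,
\[
K_jf_j=\sum_{|J|\text{ odd}}2^{1-|J|}\,\widehat f_{j,x_j}(J)\prod_{a\in J}\alpha_j(a)\xi_j(a).
\]
For fixed $\omega$, the products indexed by distinct pairs $(j,J)$ are orthogonal.
Indeed, average first over the table with the larger index; the indicators in both products depend only on earlier tables.
Each product has second moment at most $p_j$, with equality if $|J|=1$.

Write $f_j=\ell_j+r_j$, where $\ell_j$ is the linear part.
It follows that $\|K_j\ell_j\|^2=p_j\|\ell_j\|^2$ and $16\|K_jr_j\|^2\le p_j\|r_j\|^2$.
We have $g=\frac1m\sum_jK_j\ell_j$; set $h=\frac1m\sum_jK_jr_j$.
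Completing the square and using orthogonality,
\[
Q(f)=\|f_0-g-h\|^2+\frac1{m^2}\sum_j\big(p_j\|r_j\|^2-\|K_jr_j\|^2\big)
\ge\|f_0-g-h\|^2+15\|h\|^2 .
\]
The right side is at least $\frac12\|f_0-g\|^2$.
If every $r_j$ is zero, the equality gives the second claim.
\end{proof}

\begin{proof}[Proof of items 1 and 3 of Theorem~\ref{thm:weighted}]
Let $z$ satisfy the game, and let $z_{j,x}\in\Sigma_j(x)$ be its restriction to the ball.
Set
\[
f(j,x,\zeta)=\zeta(z_{j,x}),\qquad f(\omega,\xi)=S_t(z_{t,x_t})/m .
\]
This function is odd, bounded by $1$, and linear in each table $\zeta$.
Also $f_0=g$, so $Q(f)=0$.
By \eqref{eq:gamma} and \eqref{eq:pj},
\[
\gain(f)=\frac{\gamma}{2m^3}\|f_0\|^2\ge(1+3/m)(1-1/m)\eps\ge(1+1/m)\eps .
\]

For item 3, let $f$ be any real function.
Taking the odd part does not increase $\|f_0\|$, so Lemmas~\ref{lem:odd} and~\ref{lem:penalty} give $\gain(f)\le(1+4/m)\eps\|f_0\|^2$.
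The edges inside layer $0$ give $\E_\pi f^2\ge(1-7/m)\|f_0\|^2$.
Hence $\lambda_{\min}(\Gamma)\ge-2\eps(1+4/m)/(1-7/m)\ge-2(1+\kappa)\eps$.
\end{proof}

\section{Gaussian Tails from Inconsistent Labels}
\label{sec:tails}

Fix a walk $\omega$ and vectors $w_j\in\R^{\Sigma_j}$ with $\sum_aw_j(a)^2\le1$.
We regard $w_j^2$ as a sub-probability distribution on labels, and measure the consistency of these distributions by their \emph{overlap}
\[
\ov(w)=\sum_{i<j}\ \sum_{a\in\Sigma_j}w_j(a)^2\,w_i(a|_i)^2 .
\]
The next theorem says that when the overlap is small, the sum \eqref{eq:g} fits in $[-1,1]$ no better than a Gaussian.

\begin{theorem}\label{thm:tails}
Let $\kappa\in(0,1]$, and let $\eps$ be sufficiently small in terms of $\kappa$.
Let $g=\frac1m\sum_{j,a}w_j(a)\alpha_j(a)\xi_j(a)$.
If $\ov(w)\le\tau^2$ and $\E_\xi g^2\ge(1+\kappa)/(2L)$, then
\[
\E_\xi\,(|g|-1)_+^2\ \ge\ \eps^{1-\kappa/10}.
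\]
\end{theorem}

In a game of small value, the overlap is small on almost every walk.

\begin{lemma}\label{lem:overlap}
Suppose the game has value at most $\delta$.
For each $j$ and $x$, let $w_{j,x}\in\R^{\Sigma_j(x)}$ satisfy $\sum_aw_{j,x}(a)^2\le1$.
Then $\E_\omega\ov(w_{1,x_1},\dots,w_{t,x_t})\le t^2\delta$.
\end{lemma}

\begin{proof}
Choose probability distributions $\mu_{j,x}\ge w_{j,x}^2$, and fix $i<j$.
It suffices to show that $\Pr[a|_i=b]\le\delta$, where $b\sim\mu_{i,x_i}$ and $a\sim\mu_{j,x_j}$ are independent given $\omega$.

Define two independent random labelings of $X$.
The first gives $x$ the label $b(x)$, for $b\sim\mu_{i,x}$.
The second walks $j-i-1$ steps from $y$ to a vertex $y'$, samples $a\sim\mu_{j,y'}$, and gives $y$ the label $a(y)$.

The step from $x_i$ to $x_{i+1}$ follows a uniform oriented edge.
Given this edge, the pair $(b(x_i),a(x_{i+1}))$ is distributed as the first labeling at its tail and the second labeling at its head.
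If $a|_i=b$, this pair equals $(a(x_i),a(x_{i+1}))$, which satisfies the edge because $a\in\Sigma_j$.
For either orientation, using one labeling on each side of the bipartition satisfies at most a $\delta$ fraction of the edges.
\end{proof}

These two statements complete the analysis of the reduction.

\begin{proof}[Proof of item 2 of Theorem~\ref{thm:weighted}]
Let $|f|\le1$.
By Lemma~\ref{lem:odd} we may assume that $f$ is odd.
Parseval's identity gives $\sum_aw_{j,x}(a)^2\le1$.
With $g$ as in \eqref{eq:g}, put $\Delta(\omega)=(\E_\xi(f_0-g)^2)^{1/2}$.
Lemmas~\ref{lem:odd} and~\ref{lem:penalty} give
\[
2m^3\gain(f)\le\E_\omega\Phi(\omega),\qquad\text{where}\quad
\Phi(\omega)=\gamma\E_\xi f_0^2-\tfrac12\Delta(\omega)^2\le\gamma .
\]
By Lemma~\ref{lem:overlap} and Markov's inequality, the overlap exceeds $\tau^2$ with probability at most $t^2\tau$.

Consider a walk with overlap at most $\tau^2$ and $\Phi(\omega)>0$.
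Since $|f_0|\le1$ and $\gamma=\eps^{1-o(1)}$,
\[
\E_\xi(|g|-1)_+^2\le\Delta(\omega)^2<2\gamma<\eps^{1-\kappa/10}.
\]
Theorem~\ref{thm:tails} then forces $\E_\xi g^2<(1+\kappa)/(2L)$.
By the triangle inequality,
\[
\E_\xi f_0^2\le\Big(\sqrt{\tfrac{1+\kappa}{2L}}+\sqrt{2\gamma}\Big)^2\le\frac{1+2\kappa}{2L}.
\]
Averaging over $\omega$ and using \eqref{eq:gamma},
\[
\gain(f)\le(1+4/m)\,\eps\,\Big(\frac{1+2\kappa}{2L}+t^2\tau\Big)\le\frac{(1+3\kappa)\eps}{2L}.\qedhere
\]
\end{proof}

It remains to prove Theorem~\ref{thm:tails}.
We first apply Cram\'er's change of measure to a martingale whose quadratic variation is nearly constant.

\begin{lemma}\label{lem:cramer}
Let $\chi_1,\chi_2,\dots$ be finitely many independent uniform signs, and let $c_s\in[-1/m,1/m]$ be a function of $\chi_1,\dots,\chi_{s-1}$.
Put $Y=\sum_sc_s\chi_s$, $V=\sum_sc_s^2$ and $v=\E V$.
Suppose that $V\le m$ always, $v\ge1/(2L)$, and $\Var V\le t^2\tau$.
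If $L$ is sufficiently large, then for every $1\le r\le\sqrt{2L}$,
\[
\Pr\big[Y\ge(r-5)\sqrt v\,\big]\ \ge\ \tfrac12\,e^{-r^2/2-6r}.
\]
\end{lemma}

\begin{proof}
Let $\theta=r/\sqrt v\le2L$ and $Z=e^{\theta Y}/\prod_s\cosh(\theta c_s)$.
Averaging over the signs in reverse order shows that $\E Z=1$.
Let $\Pr^*$ be the measure with density $Z$, and let $\mathbb E^*$ be its expectation.
Under this measure, $\chi_s$ has conditional mean $\tanh(\theta c_s)$ given the earlier signs.
The same identity with $2\theta$ in place of $\theta$, together with $\cosh y\le e^{y^2/2}$, gives
\[
\E Z^2\le\E e^{2\theta Y}\le e^{2\theta^2m}\le e^{8m^2}.
\]

Let $\mathcal B$ be the event $|V-v|>v/L^2$.
Chebyshev's inequality gives $\Pr[\mathcal B]\le4L^6t^2\tau$.
Since $\tau=e^{-m^3}$, Cauchy--Schwarz gives $\Pr^*[\mathcal B]\le e^{-m}$.
Let $H=\sum_sc_s\tanh(\theta c_s)$.
Under $\Pr^*$, the difference $Y-H$ is a sum of martingale differences, so
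\[
\mathbb E^*(Y-H)^2\le\mathbb E^*V\le(1+L^{-2})v+me^{-m}\le2v .
\]
Let $\mathcal E$ be the event that $\mathcal B$ fails and $|Y-H|\le4\sqrt v$.
Then $\Pr^*[\mathcal E]\ge1-\frac18-e^{-m}\ge\frac12$.

Both $y\tanh y$ and $2\ln\cosh y$ lie between $y^2(1-y^2)$ and $y^2$, and $(\theta c_s)^2\le4/L^2$.
So on $\mathcal E$, both $\theta H$ and $2\sum_s\ln\cosh(\theta c_s)$ are within $5r^2/L^2\le1$ of $\theta^2v=r^2$.
Therefore $|\theta Y-r^2|\le4r+1\le5r$ on $\mathcal E$, which gives
\[
Y\ge(r-5)\sqrt v\qquad\text{and}\qquad\ln Z\le r^2/2+6r .
\]
Finally, $\Pr[\mathcal E]=\mathbb E^*[\mathbf1_{\mathcal E}/Z]\ge\frac12e^{-r^2/2-6r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
For $b\in\Sigma_i$, let
\[
\nu_i(b)=\sum_{j>i}\ \sum_{a\in\Sigma_j:\ a|_i=b}w_j(a)^2 .
\]
This is the total mass of the labels whose stopping decisions can depend on $\xi_i(b)$.
We have $\sum_{i,b}\nu_i(b)\le t^2$ and $\ov(w)=\sum_{i,b}w_i(b)^2\nu_i(b)$.
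So the set $C=\{(i,b):\nu_i(b)>\tau\}$ satisfies
\[
\sum_{(i,b)\in C}w_i(b)^2\le\ov(w)/\tau\le\tau .
\]
Delete these terms from $g$, leaving the indicators unchanged, and define
\[
Y=\frac1m\sum_{(j,a)\notin C}w_j(a)\alpha_j(a)\xi_j(a),\qquad
V=\frac1{m^2}\sum_{(j,a)\notin C}w_j(a)^2\alpha_j(a).
\]
The variables $\alpha_j(a)\xi_j(a)$ are pairwise orthogonal.
Hence $\E(g-Y)^2\le\tau$ and $\E V=\E Y^2\ge(1+\kappa)/(2L)-\tau$.
Also $0\le V\le t/m^2=m$.

Now condition on the signs $\xi_C$ indexed by $C$, and let $v=\E[V\mid\xi_C]$.
Flipping any other sign $\xi_i(b)$ changes $V$ by at most $\nu_i(b)\le\tau$.
By the Efron--Stein inequality, for every value of $\xi_C$,
\[
\Var(V\mid\xi_C)\le\sum_{(i,b)\notin C}\nu_i(b)^2\le t^2\tau .
\]
Since $v\le m$ and $\E v=\E V$,
\[
\Pr_{\xi_C}\Big[v\ge\frac{1+\kappa/2}{2L}\Big]\ge\frac1m\Big(\frac{\kappa}{4L}-\tau\Big)\ge\frac{\kappa}{8Lm}.
\]

Fix any $\xi_C$ in this event, and order the remaining signs by layer.
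The coefficient of each sign in $Y$ is determined by earlier signs and has magnitude at most $1/m$.
So Lemma~\ref{lem:cramer} applies, and we take $r=\sqrt{2(1-\kappa/8)L}$.
We have
\[
r\sqrt v\ge\sqrt{(1-\kappa/8)(1+\kappa/2)}\ge1+\kappa/8,
\]
and so $(r-5)\sqrt v\ge1+\kappa/16$ for large $L$.
Averaging over $\xi_C$,
\[
\E(|Y|-1)_+^2\ \ge\ \frac{\kappa}{8Lm}\cdot\Big(\frac{\kappa}{16}\Big)^2\cdot\frac12\,\eps^{1-\kappa/8}e^{-6\sqrt{2L}}\ \ge\ 4\eps^{1-\kappa/10}.
\]
The map $y\mapsto(|y|-1)_+$ is $1$-Lipschitz, and $\E(g-Y)^2\le\tau\le\eps^{1-\kappa/10}$.
The triangle inequality in $L^2$ gives $\E(|g|-1)_+^2\ge\eps^{1-\kappa/10}$.
\end{proof}

\end{document}
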